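\documentclass[oneside,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ex}{ex}

\begin{document}

\title{Duality and the Closing Lemma for Euclidean polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every geometric action on a geodesically complete, piecewise
Euclidean $\CAT(0)$ complex satisfies the duality condition of Chen and
Eberlein. The Closing Lemma conjectured by Ballmann and Buyalo follows for
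these complexes: if a single geodesic line fails to bound a flat halfplane,
then the group contains a rank one element. In particular, the Tits boundary
of such a complex has diameter $\pi$ or $\infty$, and this diameter depends
only on the quasi-isometry class of the group.

The results hold in every dimension, for arbitrary cell shapes. Closing
theorems of this kind are due to Ballmann and Brin in dimensions two and
three, and to Caprace and Sageev for cube complexes.
\end{abstract}

\maketitle

\section{Introduction}

When a group acts geometrically on a $\delta$--hyperbolic space, the geometry
at infinity of the space can be read off from the group. Hruska showed that
much of this dictionary survives for $\CAT(0)$ spaces with isolated flats,
where the visual boundary and the quasiconvex subgroups are again group
invariants (\cite{Hru05}, see also \cite{HK05}). For general $\CAT(0)$ spaces
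the boundary is not an invariant (\cite{CK00}), and even the coarsest question
of this type is open. If one geodesic in the space behaves like a hyperbolic
geodesic, must some element of the group behave like a hyperbolic element?

Our aim is to answer this question for piecewise Euclidean complexes without
free faces, with no restriction on their dimension or their flats.

A geodesic line has \emph{rank one} if it bounds no flat halfplane, and an
isometry has \emph{rank one} if it has such an axis. A group $G$ of isometries
of a $\CAT(0)$ space satisfies the \emph{duality condition} of
Chen--Eberlein (\cite{CE80}) if for every geodesic line $\gamma$ there are
$g_n\in G$ with
\[
  g_n o\to\gamma(+\infty) \quad\text{and}\quad g_n^{-1}o\to\gamma(-\infty),
\]
where $o$ is any basepoint. By a \emph{Euclidean polyhedron} we mean a locally
finite, piecewise Euclidean simplicial complex that has finitely many shapes
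of simplices and is not a point. A \emph{geometric} action on it is
simplicial, isometric, properly discontinuous, and cocompact.

\begin{theorem}[Duality]\label{thm:Duality}
Every geometric action on a geodesically complete $\CAT(0)$ Euclidean
polyhedron satisfies the duality condition.
\end{theorem}

For Riemannian manifolds, duality is a consequence of Poincar\'e recurrence,
and it is the standing hypothesis for much of the theory in
\cite[Chapter~III]{Bal95}. Whether it holds for all geometric actions on
geodesically complete $\CAT(0)$ spaces is a well-known question. Ballmann and
Brin constructed a Liouville measure for polyhedra (\cite{BB95}), but that
measure lives on the geodesics avoiding the cells of codimension two. It says
nothing about a geodesic that passes through such a cell with an angle larger
than $\pi$, and these are just the geodesics that detect negative curvature.

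Duality is what one needs in order to close up a rank one line. We obtain the
following case of the Closing Lemma conjectured by Ballmann--Buyalo
(\cite{BBu08}).

\begin{theorem}[Closing Lemma]\label{thm:Closing}
Let $G$ act geometrically on a geodesically complete $\CAT(0)$ Euclidean
polyhedron $X$. The following are equivalent.
\begin{enumerate}
\item The Tits boundary of $X$ has diameter greater than $\pi$.
\item $X$ contains a rank one line.
\item $G$ contains a rank one element.
\item $G$ contains a bi-infinite Morse quasigeodesic.
\end{enumerate}
Moreover, the pair of ends of any rank one line is a limit of pairs of ends of
rank one axes.
\end{theorem}

Ballmann--Brin proved rank rigidity, which includes the existence of rank one
elements, in dimension two (\cite{BB95}) and for Euclidean polyhedra of
dimension three (\cite{BB00}). In higher dimensions it is known in the presence
of walls: for buildings and Coxeter groups by Caprace--Fujiwara (\cite{CF10}),
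and for cube complexes by Caprace--Sageev (\cite{CS11}). For arbitrary
$\CAT(0)$ groups, a rank one element exists once the Tits diameter exceeds
$2\pi$ (\cite{BBu08}), or $3\pi/2$ (\cite{PS09}), or a somewhat smaller
constant depending on dimension (\cite{GS13}). To our knowledge,
Theorems \ref{thm:Duality} and~\ref{thm:Closing} have not previously been
proved for general Euclidean polyhedra.

Condition~(4) does not mention $X$, so we get a geometric invariant of the
group.

\begin{corollary}[The Tits diameter is an invariant]\label{cor:Invariant}
The Tits boundary of a space $X$ as in Theorem~\ref{thm:Closing} has diameter
$\pi$ or $\infty$. Two such spaces have the same Tits diameter whenever their
groups are quasi-isometric.
\end{corollary}

Condition~(2), on the other hand, can often be checked at a single point.

\begin{corollary}[One large link suffices]\label{cor:Link}
Let $K$ be a compact, connected, nonpositively curved Euclidean polyhedron
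without free faces. If the link of some vertex has diameter greater than
$\pi$, then $\pi_1K$ is infinite cyclic or acylindrically hyperbolic. In the
second case it contains a nonabelian free group.
\end{corollary}

We deduce Theorem~\ref{thm:Duality} from a conservation law.

\begin{theorem}[Angles to invariant sets are conserved]\label{thm:Conserved}
Let $G$ and $X$ be as in Theorem~\ref{thm:Closing}, and let
$A\subseteq\partial X$ be nonempty, closed, and $G$--invariant. For every
geodesic line $\gamma$, the function
\[
  t\mapsto \min_{\xi\in A}\angle_{\gamma(t)}\bigl(\gamma(+\infty),\xi\bigr)
\]
is constant.
\end{theorem}

The idea of turning an invariant set into a first integral comes from the
Riemannian theory (\cite{BE87,EH90}). Convexity makes the function monotone,
as we recall in Section~\ref{sec:Invariant}. The difficulty is to rule out
jumps at cells of high codimension, and Example~\ref{ex:Linear} shows that the
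geometry of a single link does not forbid them.

Our method is to compute the flux of the function through the $k$--cells,
weighting each cell by a topological invariant of its link. The total flux has
one sign when it is summed over $k$--cells. We show that it has the other sign
when summed over $(k-1)$--cells, and that equality excludes jumps. For links
that are graphs the required inequality is proved in Section~\ref{sec:Graphs}.
It generalizes the theorem of de~Bruijn--Erd\H{o}s that a finite linear space
has at least as many lines as points (\cite{dBE48}, see also \cite{Mot51}), and
it uses the same comparison of valences as the classical proofs. An odd integer
governs the critical case; a parity condition also appears in the work of Ricks
on one-dimensional Tits boundaries (\cite{Ric19}). In Section~\ref{sec:Links}
we reduce arbitrary links to graphs. The flux argument occupies
Section~\ref{sec:Flux}, and the remaining results are derived in
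Section~\ref{sec:Duality}.

The Closing Lemma is the dynamical half of the Rank Rigidity Conjecture. We do
not treat the geometric half, which is the classification of spaces with no
rank one line (see \cite{Sta24}). Our proof uses both the polyhedral structure
and geodesic completeness.

\section{Geometric preliminaries}\label{sec:Prelim}

Here we fix notation and record standard facts, for which we refer to
\cite{BH99} and \cite{Bal95}.

\subsection{CAT(0) spaces}

Let $X$ be a proper $\CAT(0)$ space. The Busemann function $b_\xi$ of
$\xi\in\partial X$, normalized at a basepoint, is convex and $1$--Lipschitz,
and it depends continuously on $\xi$. If $\gamma$ is a geodesic, the right
derivative of $b_\xi\circ\gamma$ at $t$ is minus the cosine of the angle at
$\gamma(t)$ between $\gamma$ and $\xi$.

\begin{theorem}[{\cite[II.9.21]{BH99}, \cite[III.3.1--3.3]{Bal95}}]
\label{thm:RankOne}
Let $X$ be a proper $\CAT(0)$ space.
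\begin{enumerate}
\item Two points of $\partial X$ are at Tits distance greater than $\pi$ if and
only if they are the ends of a rank one line.
\item Suppose $\gamma$ is a rank one line and $g_n$ are isometries with
$g_n^{\pm1}o\to\gamma(\pm\infty)$. For large $n$ the isometry $g_n$ has a rank
one axis, and the ends of these axes converge to the ends of $\gamma$.
\item An end of a rank one axis is at infinite Tits distance from every other
point of $\partial X$.
\end{enumerate}
\end{theorem}

\subsection{Euclidean polyhedra}

Let $X$ be a geodesically complete $\CAT(0)$ Euclidean polyhedron. A
\emph{cell} is an open simplex, and $\sigma\le\tau$ means that $\sigma$ is a
face of $\tau$. Maximal cells may have different dimensions. We write $V_\tau$
for the tangent space of $\tau$, so that $V_\sigma\subseteq V_\tau$ when
$\sigma\le\tau$.

The \emph{link} $L_\sigma$ is a finite piecewise spherical $\CAT(1)$ complex. A
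point $w\in L_\sigma$ is a unit vector orthogonal to $V_\sigma$ that points
into a cell $\tau(w)>\sigma$. Links carry their length metrics, so that
distinct components are at infinite distance. Two points of a link are
\emph{antipodal} if their distance is at least $\pi$. Near any point of
$\sigma$ the space $X$ is isometric to $V_\sigma\times C(L_\sigma)$, where $C$
denotes the Euclidean cone.

A geodesic consists of straight segments in cells, separated by a discrete set
of \emph{transitions}. At a transition through $\sigma$ the velocity changes
from $p-\rho w$ to $p+\rho w'$, where
\[
  p\in V_\sigma,\qquad |p|<1,\qquad \rho=\sqrt{1-|p|^2},
\]
and $w,w'\in L_\sigma$ are antipodal. All such data occur at every point of
$\sigma$. The letter $\rho$ will always be related to $p$ in this way.

\begin{definition}[Admissible]
A finite piecewise spherical complex is \emph{admissible} if it is connected,
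$\CAT(1)$, and of positive dimension, and if every local geodesic in it extends
to one defined on $\R$.
\end{definition}

By geodesic completeness, no link in $X$ is a single point, and each component
of a link is either a point or admissible. If $L$ is admissible, then $C(L)$ is
a geodesically complete $\CAT(0)$ space built from simplicial cones, and all of
the above applies to it.

In a $\CAT(1)$ space, points at distance less than $\pi$ are joined by a unique
geodesic, and a local geodesic $c\colon[0,\theta]\to L$ with $\theta\le\pi$ is
minimizing. The cone over $c$ is a flat sector in $C(L)$. Drawing straight
lines in this sector gives two facts that we use repeatedly.

\begin{lemma}[Sectors]\label{lem:Sectors}
Let $c\colon[0,\theta]\to L$ be a geodesic in an admissible complex.
\begin{enumerate}
\item If $\theta<\pi$, then from each point on the open ray through $c(0)$
there issues a geodesic ray that misses the apex and eventually has velocity
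$c(\theta)$. Every initial velocity not pointing at the apex arises from some
such $c$.
\item If $\theta=\pi$, there is a geodesic line missing the apex whose velocity
is $-c(0)$ near $-\infty$ and $c(\pi)$ near $+\infty$. \qed
\end{enumerate}
\end{lemma}

\begin{definition}[Excess]
If a link has $i$ one-point components and $j$ other components, its
\emph{excess} is $i+2j-2$. The excess $\ex(\tau)$ of a cell $\tau$, or $\ex(z)$
of a vertex $z$ of a spherical complex, is the excess of its link.
\end{definition}

Maximal cells have excess $-2$, and all other cells have nonnegative excess. A
vertex of a graph has excess $\deg z-2$.

\section{Closed invariant sets}\label{sec:Invariant}

Let $G$, $X$, and $A$ be as in Theorem~\ref{thm:Conserved}. In this section we
establish the elementary properties of the angle to $A$. For a point $x$ in a
cell $\tau$ and a unit vector $v\in V_\tau$, put
\[
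  h(x,v)=\max_{\xi\in A}\cos\angle_x(v,\xi)
        =\max_{\xi\in A}\,\langle v,\xi_x\rangle .
\]
Here $\xi_x\in V_\tau$ is the tangential component of the direction from $x$ to
$\xi$. The convex function $b_\xi|\tau$ is differentiable, with gradient
$-\xi_x$. The function $h$ is $G$--invariant and is $1$--Lipschitz in $v$.
Since each $b_\xi$ is convex, we have the following.

\begin{lemma}[Monotonicity]\label{lem:Monotone}
Along any geodesic $\gamma$, the function $h\bigl(\gamma(t),\gamma'(t)\bigr)$,
defined away from transitions, is nonincreasing. \qed
\end{lemma}

\begin{lemma}[Continuity]\label{lem:Continuous}
Suppose $x_j\in\tau$ converge to $x\in\sigma\le\tau$, and let $v\in V_\sigma$.
Then $h(x_j,v)\to h(x,v)$.
\end{lemma}

\begin{proof}
If $\xi_j\to\xi$, then the convex functions $t\mapsto b_{\xi_j}(x_j+tv)$
converge on a fixed interval about $0$ to the differentiable function
$t\mapsto b_\xi(x+tv)$. So their derivatives at $0$ converge. Now use the
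compactness of $A$.
\end{proof}

\begin{lemma}\label{lem:Parallel}
Let $\tau$ be a maximal cell. If $h$ is constant along every straight segment
in $\tau$, then $h(x,v)$ is independent of $x\in\tau$.
\end{lemma}

\begin{proof}
Since $\tau$ is maximal, each $\xi_y$ with $y\in\tau$ is a unit vector. Suppose
the ball of radius $3r$ about $x$ lies in $\tau$. For $|y-x|\le r$ and
$|z|\le r$, comparison with the point $y+r\xi_y$ gives
\begin{equation}\label{eq:Upper}
  b_\xi(y+z)\le b_\xi(y)-r+|z-r\xi_y|
   \le b_\xi(y)-\langle\xi_y,z\rangle+|z|^2/2r .
\end{equation}
Choose $\xi\in A$ realizing $h(x+rv,v)=h(x,v)$. On the segment $[x,x+rv]$ the
derivative of $-b_\xi$ is nonincreasing, is at most $h(x,v)$, and equals
$h(x,v)$ at the end. Thus $b_\xi$ is affine on the segment. Its supporting
affine function at $x$ therefore also supports it at $x+rv$, so
$\xi_{x+rv}=\xi_x$. Convexity at $x$ and \eqref{eq:Upper} at $y=x+rv$ now give
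\[
  h(x+z,v)\ge\frac{b_\xi(x+z)-b_\xi(x+z+rv)}{r}\ge h(x,v)-\frac{|z|^2}{2r^2}.
\]
For small $z$ we may exchange the roles of $x$ and $x+z$, after decreasing $r$.
Hence $h(\cdot,v)$ has zero derivative everywhere in $\tau$.
\end{proof}

\section{Graphs}\label{sec:Graphs}

This section proves the basic inequality for one-dimensional links. We consider
continuous functions $E$ on an admissible complex $L$ with two properties:
\begin{itemize}
\item[(a)] $E\bigl(c(\pi)\bigr)=-E\bigl(c(0)\bigr)$ for every local geodesic
$c\colon[0,\pi]\to L$;
\item[(b)] $E(w)+E(w')\le0$ whenever $w$ and $w'$ are antipodal.
\end{itemize}
If $L$ has diameter $\pi$, then (a) forces equality in (b). In general it does
not.

\begin{example}\label{ex:Linear}
Take a finite linear space: any two points lie on a unique line, each line has
at least two points, and there are at least two lines. Let $L$ be its incidence
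graph, with edges of length $\pi/3$. Let $E$ be $1$ on points, $-1$ on lines,
and affine on edges. Then (a) holds. Two points of $L$ at distances $s$ and $s'$
from the point-ends of their edges are within $s+s'+2\pi/3$ of each other, and
(b) follows. Two disjoint lines give a strict inequality in~(b).

The sum $\sum_z(\deg z-2)E(z)$ is twice the number of lines minus twice the
number of points. So the next proposition contains the de~Bruijn--Erd\H{o}s
theorem.
\end{example}

\begin{proposition}\label{prop:Graph}
Let $L$ be an admissible graph, and let $E\not\equiv0$ satisfy \textup{(a)} and
\textup{(b)}. Then
\[
  \sum_z(\deg z-2)\,E(z)\ge0,
\]
and equality implies that $\diam L=\pi$.
\end{proposition}

\begin{proof}
If $L$ is a circle, the sum vanishes. Were the circle longer than $2\pi$, then
(a) and (b) would give $E(t)\le E(t+s)$ for all $t$ and all small $s\ge0$. Then
$E$ would be constant, hence zero. So we may assume that some vertex $z_0$ has
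valence at least three.

\emph{Step 1: a bipartite structure.} Any two locally geodesic rays issuing from
a vertex of valence at least three have a common backward extension. By (a), $E$
restricts to the same function on both. Hence there is an even function $f$ on
$\R$ such that $E\circ c=f$ for every local geodesic with $c(0)=z_0$. We have
$f(t+\pi)=-f(t)$ and $f\not\equiv0$. So the least period of $f$ is $2\ell$,
where $\ell=\pi/m$ and $m$ is odd.

If $c(T)$ also has valence at least three, then $f$ is symmetric about $T$, so
$T\in\ell\Z$. We may therefore give $L$ a graph structure in which all edges have
length $\ell$; this changes only vertices of valence two. A reduced loop at $z_0$
with $j$ edges makes $j\ell$ a period of $f$, so $j$ is even. Thus $L$ is
bipartite.

Fix one of the two colors. At the point of any edge at distance $s$ from its end
of that color, $E$ has a value $g(s)$ independent of the edge. The function $g$
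is nonconstant and satisfies $g(\ell-s)=-g(s)$. In particular there is $\mu\ge0$
such that $E=\mu$ on one color class $P$ and $E=-\mu$ on the other class $Q$.

\emph{Step 2: far pairs.} Call two vertices \emph{far} if their distance is
$\pi+\ell$. They then have the same color, which we use to define $g$. On a
geodesic between them, the points at distances $s$ and $s'$ from the two ends are
antipodal whenever $s+s'\le\ell$. So (b) gives $g(s)\le g(\ell-s')$. Thus $g$ is
nondecreasing, and $g(0)<0$. We conclude that far pairs exist only when $\mu>0$,
and that they always lie in $Q$.

If there is no far pair, then vertices of the same color are within $\pi-\ell$
of each other. Two arbitrary points are then joined by a path through the
$P$--ends of their edges and by a path through the $Q$--ends, of total length at
most $2\pi$. So $\diam L=\pi$ in this case.

\emph{Step 3: valences.} Let $p\in P$ and $q\in Q$ be at distance $\pi$. No
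neighbor of $q$ is far from $p$, so every edge at $q$ begins a geodesic to $p$.
These geodesics arrive along distinct edges, since $L$ has no cycle shorter than
$2\pi$. Hence $\deg q\le\deg p$. If $q,q'$ is a far pair and $p$ is the last
vertex before $q'$ on a geodesic from $q$, then the edge from $p$ to $q'$ is not
among these arriving edges, so $\deg q<\deg p$.

Give each reduced edge path $\gamma=(z_0',\dots,z_m')$ the weight
\[
  W(\gamma)=\prod_{0<i<m}\frac1{\deg z_i'-1}.
\]
The paths starting at a vertex $z$ have total weight $\deg z$, and so do the
paths ending at $z$. The ends of each path are at distance $\pi$ and have
different colors. Summing over the paths from a vertex $p_\gamma\in P$ to a vertex
$q_\gamma\in Q$, we obtain
\[
  \sum_z(\deg z-2)E(z)
  =\mu\sum_\gamma W(\gamma)
     \Bigl(\frac2{\deg q_\gamma}-\frac2{\deg p_\gamma}\Bigr).
\]
This is nonnegative, and it is positive if there is a far pair.
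\end{proof}

\section{Links of arbitrary dimension}\label{sec:Links}

We now extend Proposition~\ref{prop:Graph} to all admissible complexes $L$.
Throughout this section a \emph{cell} is a cell of the cone $C(L)$ other than
the apex.

\begin{definition}[Odd integral]
An \emph{odd integral} $e$ is a family of continuous odd functions $e_\tau$ on
the unit spheres of the spaces $V_\tau$, compatible with restriction to faces,
that is constant on the velocities of each geodesic missing the apex. Its
\emph{radial part} is the function $E(w)=e_{\tau(w)}(w)$ on $L$.
\end{definition}

By Lemma~\ref{lem:Sectors}(2), the radial part satisfies (a). Moreover, for each
maximal cell $\Delta$, every value of $E$ is a value of $e_\Delta$. Indeed, join
a point of $\Delta\cap L$ to $w$ by a local geodesic $c$ of length $\theta+j\pi$
with $0\le\theta<\pi$. Then $E(w)=\pm E\bigl(c(\theta)\bigr)$, and
Lemma~\ref{lem:Sectors}(1) applies. So if $E\not\equiv0$, no $e_\Delta$ vanishes
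identically.

\begin{proposition}[Link inequality]\label{prop:Link}
Let $L$ be admissible, and let $E\not\equiv0$ be the radial part of an odd
integral. If $E$ satisfies \textup{(b)}, then
\[
  \sum_{z}\ex(z)\,E(z)\ge0,
\]
where the sum is over the vertices of $L$. Equality implies that $\diam L=\pi$.
\end{proposition}

The idea is that, unless the statement is trivial, the higher dimensional parts
of $L$ are suspensions and can be replaced by circles. We begin by breaking
transitions into simple pieces.

\begin{definition}[Moves]
A cell $\sigma$ is \emph{smooth} if its link consists of two points. It is
\emph{scattering} if it is not smooth and its link has diameter greater than
$\pi$. Let $\Delta,\Delta'>\sigma$ be maximal cells, and write
$V_\Delta=V_\sigma\oplus N$ and $V_{\Delta'}=V_\sigma\oplus N'$ orthogonally. A
\emph{move} across $\sigma$ replaces a unit vector of $V_\Delta$ by one of
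$V_{\Delta'}$, as follows.
\begin{itemize}
\item If $\sigma$ is smooth with link $\{w,w'\}$, where $\Delta=\tau(w)$ and
$\Delta'=\tau(w')$, the move replaces $p+tw$ by $p-tw'$.
\item If $\sigma$ is scattering, a move replaces $p+n$ by any $p+n'$, where
$n\in N$, $n'\in N'$, and $|n|=|n'|$.
\end{itemize}
\end{definition}

Every cell with disconnected link is smooth or scattering.

\begin{lemma}\label{lem:Moves}
\leavevmode
\begin{enumerate}
\item Any two maximal cells $\Delta,\Delta'\ge\tau$ are joined by a chain of
maximal cells in which consecutive terms share a face $\sigma\ge\tau$ with
disconnected link. Thus each unit vector of $V_\tau$ is carried from $\Delta$ to
$\Delta'$ by moves.
\item Any two velocities of a geodesic missing the apex, regarded as vectors in
maximal cells, are related by finitely many moves.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) use downward induction on $\dim\tau$. There is nothing to prove if $\tau$
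is maximal. If its link is disconnected, take $\sigma=\tau$. If its link is
connected, then $\Delta$ and $\Delta'$ are joined by a chain of maximal cells in
which consecutive terms share a face strictly larger than $\tau$, and the
inductive hypothesis applies.

For (2) it suffices, by (1), to treat one transition from $p-\rho w$ to
$p+\rho w'$ through a cell $\sigma$. Use downward induction on $\dim\sigma$. If
$d(w,w')>\pi$, the transition is a move. If $d(w,w')=\pi$, then
Lemma~\ref{lem:Sectors}(2) provides a geodesic in $V_\sigma\times C(L_\sigma)$
with the same initial and final velocities, all of whose transitions are through
larger cells.
\end{proof}

The next lemma uses an argument with antipodes of the kind found in \cite{Lyt05}.

\begin{lemma}\label{lem:Scatter}
Moves preserve every odd integral.
\end{lemma}

\begin{proof}
This is clear across a smooth cell. Let $\sigma$ be scattering and fix
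$p\in V_\sigma$ with $|p|<1$. The continuous functions
$F^\pm(w)=e(p\pm\rho w)$ on $L_\sigma$ satisfy $F^-(w)=F^+(w')$ for antipodal
$w,w'$. So $F^+$ agrees on any two points with a common antipode. We claim that
$F^+$ is constant.

If $L_\sigma$ has at least three components, any two points have a common
antipode. If it has two, then $F^+$ is constant on each. One of them is
admissible, and so contains an antipodal pair $w,\bar w$. Since $\bar w$ is also
antipodal to the other component, the two constants agree.

Suppose $L_\sigma$ is connected. Extending geodesics shows that, given $s$ and
$y$, there is an antipode of $s$ at distance $\max\{0,\pi-d(s,y)\}$ from $y$.
Choose $w,\bar w$ with $d(w,\bar w)>\pi$. Suppose a nonempty level set of $F^+$
misses $w$, and let $s$ be a point of it nearest to $w$, at distance $\delta>0$.
Then $d(s,\bar w)>\pi-\delta$, so $s$ has an antipode $\bar s$ with
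$d(\bar s,\bar w)<\delta$. Then $d(\bar s,w)>\pi-\delta$, so $\bar s$ has an
antipode $s'$ with $d(s',w)<\delta$. But $F^+(s')=F^+(s)$, a contradiction. This
proves the claim.

Thus $F^+$ and $F^-$ are equal to one constant. If $\dim N=1$, this says that
$e(p+\rho n)$ equals that constant for each unit $n\in N$. If $\dim N\ge2$, the
same holds because Lemma~\ref{lem:Sectors}(1) gives a geodesic in
$V_\sigma\times C(L_\sigma)$ with initial velocity $p+\rho n$ and final velocity
$p+\rho w$ for some $w\in L_\sigma$.
\end{proof}

Now fix an odd integral $e$ with $E\not\equiv0$. For a maximal cell $\Delta$,
call a subspace $U\subseteq V_\Delta$ \emph{round} if $e_\Delta$ is invariant
under the group $O(U)$, acting trivially on $U^\perp$. By
Lemma~\ref{lem:Scatter}, the normal space $N$ of a scattering face is round.

Recall that in dimension at least three, the orthogonal groups of two distinct
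hyperplanes generate the full orthogonal group. It follows that if $U$ and $U'$
are round and not orthogonal, and $\dim U\ge2$, then $U+U'$ is round. Indeed,
$U'$ is spanned by vectors $\alpha$ not orthogonal to $U$. If $\alpha\notin U$,
the reflection in $\alpha$ carries $U$ to a different hyperplane of
$U+\R\alpha$, so these vectors can be adjoined one at a time.

The maximal round subspaces of dimension at least two are therefore pairwise
orthogonal. We call them \emph{blocks} and write $K_\Delta$ for the product of
their orthogonal groups. We say $\Delta$ is \emph{zonal} if $\dim V_\Delta\ge3$
and $V_\Delta$ contains a round hyperplane. The line orthogonal to this
hyperplane is the \emph{axis}. It is unique, because $e_\Delta$ is not constant.

\begin{lemma}\label{lem:Zonal}
Suppose every vertex of $L$ has connected link and $\diam L>\pi$. Then some
maximal cell is zonal.
\end{lemma}

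\begin{proof}
We first show that the moves from $\Delta$ to $\Delta'$ across $\sigma$ carry each
$K_\Delta$--orbit into at most two $K_{\Delta'}$--orbits. This is clear if
$\sigma$ is smooth. If $\sigma$ is scattering, then $e_\Delta(p+n)$ and
$e_{\Delta'}(p+n')$ are given by the same function of $p$. Either $N$ lies in a
block $U\oplus N$ with $U\subseteq V_\sigma$, or $N$ is a line orthogonal to all
blocks, in which case we put $U=0$. The remaining blocks $B_i$ lie in $V_\sigma$.
The subspaces $U\oplus N'$ and $B_i$ are round in $V_{\Delta'}$, and the image of
a $K_\Delta$--orbit lies in one orbit of $O(U\oplus N')\times\prod O(B_i)$. All of
these factors lie in $K_{\Delta'}$, except possibly the first when it has order
two.

Choose points $u,u'\in L$ with $d(u,u')>\pi$ and with $u'$ in a maximal cell
$\Delta$. Let $w$ be the point of a geodesic from $u$ to $u'$ at distance
$\pi+\epsilon$ from $u'$. For small $\epsilon>0$ the function $d(w,\cdot)-\pi$
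changes sign on the open simplex $\Delta\cap L$, so its zero set separates this
simplex. By Lemmas \ref{lem:Sectors}(2) and~\ref{lem:Moves}, every point of the
zero set is obtained from $-w$ by moves. So the zero set lies in countably many
$K_\Delta$--orbits. One of these must have codimension at most one in the unit
sphere of $V_\Delta$.

If there are $r$ blocks and $V_0$ is the orthogonal complement of their sum, this
means that $\dim V_0+r\le2$. We cannot have $V_0=0$, for then $e_\Delta$ would be
both even and odd. Also $\dim V_\Delta\ge3$, since a maximal edge of $L$ would
give an isolated point in a vertex link. Hence $V_0$ is a line and $r=1$.
\end{proof}

\begin{lemma}[Spindles]\label{lem:Spindle}
Suppose every vertex of $L$ has connected link and some maximal cell is zonal.
Then all maximal cells are zonal, and there are two \emph{poles} $y_\pm\in L$ with
the following properties.
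\begin{enumerate}
\item $d(y_+,y)+d(y,y_-)=\pi$ for every $y\in L$. In particular $\diam L=\pi$.
\item $E(y)$ depends only on $d(y_+,y)$.
\item A point of $L$ that lies in the closure of a maximal cell and on its axis
is a pole.
\end{enumerate}
\end{lemma}

\begin{proof}
In a zonal cell we have $e_\Delta(v)=g\bigl(\langle v,a_\Delta\rangle\bigr)$ for a
unit vector $a_\Delta$ and a nonzero odd function $g$. Once $g$ is fixed,
$a_\Delta$ is unique. Across a smooth face, the neighboring cell has the same
description, with the vector obtained from $a_\Delta$ by the move. If $\sigma$ is
a scattering face, then $O(N)$ preserves $e_\Delta$ and so fixes $a_\Delta$. Thus
$a_\Delta\in V_\sigma$, and each maximal $\Delta'>\sigma$ has the same description
with $a_{\Delta'}=a_\Delta$.

Since $L$ is connected, Lemma~\ref{lem:Moves}(1) shows that $a_\Delta$ is defined
for all maximal cells, and we have just seen that moves preserve
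$\langle v,a_\Delta\rangle$. By Lemma~\ref{lem:Moves}, the formula
$\lambda(y)=\langle y,a_\Delta\rangle$ defines a continuous function on $C(L)$
that is affine along geodesics missing the apex. It is therefore linear on flat
sectors, so $(\lambda\circ c)''=-\lambda\circ c$ for each local geodesic $c$ in
$L$.

Let $Y_\pm=\{\,y\in L\mid\lambda(y)=\pm1\,\}$. These sets are finite, and
$\theta=\arccos\lambda$ is $1$--Lipschitz on $L$. If $y$ lies in a maximal cell
$\Delta$, then a local geodesic leaving $y$ toward $a_\Delta$ reaches $Y_+$ at time
$\theta(y)$. By continuity $d(y,Y_+)=\theta(y)$ for all $y\in L$, and likewise
$d(y,Y_-)=\pi-\theta(y)$.

Along a geodesic issuing from $Y_+$ we have $\lambda=\cos t$, so distinct points of
$Y_+$ are at least $2\pi$ apart. The open $\pi$--balls about them are thus
disjoint, and they cover $L-Y_-$. This set is connected, since $L$ has no local cut
points. So $Y_+$ is a single point $y_+$, and similarly $Y_-=\{y_-\}$. The three
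assertions follow.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Link}]
Let $Z$ be the set of vertices of positive excess. Every other vertex has a link
that is connected or consists of two points.

If $Z$ is empty, the sum vanishes, and either $L$ is a circle or all vertex links
are connected. Then $\diam L=\pi$, by Proposition~\ref{prop:Graph} in the first
case and by Lemmas \ref{lem:Zonal} and~\ref{lem:Spindle} in the second.

Otherwise cut $L$ along $Z$, replacing each $z\in Z$ by one vertex for each
component of its link. Each resulting piece is either an arc or a complex $S$ with
connected vertex links. Such a piece $S$ maps to $L$ by a local isometry, so it is
locally $\CAT(1)$ and has no closed geodesic shorter than $2\pi$. Its local
geodesics extend. Hence $S$ is admissible, and $e$ restricts to an odd integral on
$C(S)$ that is nonzero on each maximal cell.

For $z\in Z$, the ray through $z$ is a scattering cell of $C(L)$. So each maximal
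cell of $C(S)$ adjacent to a copy of this ray is zonal, with axis through $z$. By
Lemma~\ref{lem:Spindle}, the piece $S$ has two poles, and it is attached to the
rest of $L$ only at its poles.

In each piece $S$ choose a local geodesic of length $2\pi$ with midpoint $y_+$.
Both of its ends are at $y_-$. Its two points at distance $\pi/2$ from $y_+$ are at
distance $\pi$ from each other, so the arc of length $\pi$ joining them through
$y_-$ is also a geodesic. We have found an isometrically embedded circle in $S$
through both poles. Let $\bar L\subseteq L$ be the union of these circles and of
the pieces that are arcs.

The graph $\bar L$ is connected and has no vertex of valence one. Its local
geodesics are local geodesics of $L$. So $\bar L$ is admissible and $E|\bar L$
satisfies (a). A geodesic of $L$ of length less than $\pi$ between points of
$\bar L$ stays in $\bar L$: cut it at $Z$, and use the uniqueness of geodesics in
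each piece. So $E|\bar L$ satisfies (b). By Lemma~\ref{lem:Spindle}(2) it is not
identically zero.

Each $z\in Z$ has valence $\ex(z)+2$ in $\bar L$, and all other points have valence
two. The inequality now follows from Proposition~\ref{prop:Graph}, and equality
implies $\diam\bar L=\pi$. In that case consider any two points of $L$. If they lie
in one piece $S$, they are within $\pi$ of each other. If not, slide each to a point
of $\bar L$ in its own piece without changing its distances to the poles. A shortest
path in $\bar L$ between the new points enters and leaves pieces through their
poles or endpoints, so it yields a path of no greater length between the old points.
Thus $\diam L=\pi$.
\end{proof}

\section{The conservation law}\label{sec:Flux}

In this section we combine the link inequality with a count over the quotient of
$X$ to prove Theorem~\ref{thm:Conserved}. The function $h$ is the one defined in
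Section~\ref{sec:Invariant}.

\begin{proof}[Proof of Theorem~\ref{thm:Conserved}]
We prove the following statement by downward induction on $k$.
\begin{itemize}
\item[$(*_k)$] On each cell $\tau$ of dimension greater than $k$, the function
$h(x,v)=h_\tau(v)$ is independent of $x$, and $h$ is preserved by all transitions
through cells of dimension at least $k$.
\end{itemize}
The statement is empty for $k=\dim X$. For $k=0$ it says that the function in the
theorem is constant away from transitions. Being monotone, it is then constant.

Assume $(*_k)$, where $k\ge1$. By Lemma~\ref{lem:Continuous}, $h$ is also
independent of $x$ on each $k$--cell that is not maximal, and the functions $h_\tau$
are compatible with restriction to faces.

Let $\sigma$ be a $(k-1)$--cell and $B$ the open unit ball of $V_\sigma$. For
$x\in\sigma$, $p\in B$, and $w\in L_\sigma$, Lemma~\ref{lem:Monotone} allows us to
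define the values of $h$ on departure and on arrival,
\[
  h^\pm(x,p,w)=\lim_{t\downarrow0}h\bigl(x\pm t(p\pm\rho w),\ p\pm\rho w\bigr).
\]
It also gives
\begin{equation}\label{eq:Jump}
  h^-(x,p,w)\ge h^+(x,p,w')\quad\text{for antipodal $w,w'$.}
\end{equation}
Put
\[
  E_x(w)=\int_B\bigl(h^+(x,p,w)-h^-(x,p,w)\bigr)\,dp .
\]
(When $k=1$, both $B$ and $\sigma$ are points of measure one.) Applying
\eqref{eq:Jump} to $(w,w')$ and to $(w',w)$ shows that $E_x$ satisfies (b) on
$L_\sigma$. The vertices $w_\tau$ of $L_\sigma$ correspond to the $k$--cells
$\tau>\sigma$, and $\ex(w_\tau)=\ex(\tau)$.

\emph{Step 1: the sum around a $(k-1)$--cell.} We claim that
\begin{equation}\label{eq:Local}
  \sum_{\tau>\sigma}\ex(\tau)\,E_x(w_\tau)\ge0,
\end{equation}
and that equality implies $E_x(w)+E_x(w')=0$ for all antipodal $w,w'$.

Let $L$ be a component of $L_\sigma$ of positive dimension. The cells of $C(L)$
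other than the apex correspond to cells $\tau$ of $X$ on which $h$ is independent of
$x$. For a unit vector $n\in V_\tau$ orthogonal to $V_\sigma$, set
\[
  e_\tau(n)=\int_B\bigl(h_\tau(p+\rho n)-h_\tau(p-\rho n)\bigr)\,dp .
\]
If $\beta$ is a geodesic of $C(L)$ missing the apex, then
$t\mapsto\bigl(tp,\beta(\pm\rho t)\bigr)$ are geodesics of $V_\sigma\times C(L)$.
After rescaling, their compact subsegments are geodesics of $X$ whose transitions are
through cells of dimension at least $k$. By $(*_k)$, the family $e$ is an odd
integral. Its radial part is $E_x|L$. So $E_x|L$ satisfies (a), and by
Proposition~\ref{prop:Link} the vertices of $L$ contribute a nonnegative amount to
\eqref{eq:Local}. There are now three cases for a nonempty link.

If $L_\sigma$ is connected, equality implies that $E_x\equiv0$ or
$\diam L_\sigma=\pi$. The claim follows from (a).

If $L_\sigma$ is a finite set, it has at least two points. All weights are $-2$, and
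every pair of distinct points is antipodal. The claim follows by summing (b) over all
pairs.

Otherwise $L_\sigma$ is disconnected and has a component of positive dimension. By
(a), the maximum of $E_x$ on such a component is nonnegative. By (b), we have
$E_x\le0$ at each isolated point. These points have weight $-2$, which proves
\eqref{eq:Local}. In case of equality $E_x$ vanishes at the isolated points. Then its
maximum on every component is nonnegative, so all these maxima are zero by (b). Now
(a) gives $E_x\equiv0$.

\emph{Step 2: the sum around a $k$--cell.} Let $\tau$ be a $k$--cell, and for each
$(k-1)$--dimensional face $\sigma$ put
\[
  I(\sigma,\tau)=\int_\sigma E_x(w_\tau)\,dx .
\]
Consider the oriented chords of $\tau$ with their standard measure, namely spherical
measure for the direction $v$ times Lebesgue measure on $v^\perp$. In terms of the
point $x\in\sigma$ where a chord enters and the component $p$ of $v$ along $\sigma$,
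this measure is $|\langle v,w_\tau\rangle|\,dv\,dx=dp\,dx$. The same holds for the
point where it exits. Consequently $\sum_{\sigma<\tau}I(\sigma,\tau)$ is the integral,
over all chords, of the value of $h$ on entry minus its value on exit.

If $\tau$ is not maximal, this integral is zero. If $\tau$ is maximal, it is
nonnegative by Lemma~\ref{lem:Monotone}, and $\ex(\tau)=-2$. In both cases
\begin{equation}\label{eq:Cell}
  \ex(\tau)\sum_{\sigma<\tau}I(\sigma,\tau)\le0 .
\end{equation}

\emph{Step 3: comparison.} The quantity $\ex(\tau)I(\sigma,\tau)$ is $G$--invariant.
There are finitely many orbits of cells, and their stabilizers $G_\sigma$ and $G_\tau$
are finite. Counting orbits of incident pairs in two ways gives
\[
  \sum_{[\sigma]}\frac1{|G_\sigma|}\sum_{\tau>\sigma}\ex(\tau)I(\sigma,\tau)
  =\sum_{[\tau]}\frac1{|G_\tau|}\sum_{\sigma<\tau}\ex(\tau)I(\sigma,\tau).
\]
By \eqref{eq:Local} each inner sum on the left is nonnegative. By \eqref{eq:Cell} each
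inner sum on the right is nonpositive. So all of them vanish.

In a maximal $k$--cell, $h$ is therefore constant along almost every chord, and hence
along every chord by continuity. By Lemma~\ref{lem:Parallel} it is independent of $x$.
Thus $E_x$ is independent of $x\in\sigma$, and equality holds in \eqref{eq:Local}. For
antipodal $w,w'$ we get $E_x(w)+E_x(w')=0$. So \eqref{eq:Jump} is an equality for
almost every $p$, and by continuity for every $p$. This establishes $(*_{k-1})$.
\end{proof}

\section{Duality and rank one}\label{sec:Duality}

It remains to derive the other results of the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:Duality}]
Let $\gamma$ be a geodesic line, and put $o=\gamma(0)$. Let $A$ be the set of
$\eta\in\partial X$ for which there are $g_n\in G$ with $g_no\to\eta$ and
$g_n^{-1}o\to\gamma(-\infty)$. This set is closed. It is $G$--invariant, since $g_n$
may be replaced by $gg_n$. We must show that $\gamma(+\infty)\in A$.

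By cocompactness there are $t_n\to\infty$ and $g_n\in G$ such that the lines
$t\mapsto g_n\gamma(t-t_n)$ converge to a line $\gamma_\infty$. Then $g_n^{-1}o$ stays
at bounded distance from $\gamma(-t_n)$, while $g_no$ converges to
$\eta=\gamma_\infty(+\infty)$. So $\eta\in A$.

Along $\gamma\bigl([-t_n,1-t_n]\bigr)$ the Busemann function of $g_n^{-1}\eta\in A$
decreases by an amount tending to $1$. Hence the constant angle in
Theorem~\ref{thm:Conserved} is zero. So for each $t>0$ there is $\xi_t\in A$ such that
$b_{\xi_t}\circ\gamma$ has right derivative $-1$ at $t$. By convexity it has slope $-1$
on all of $[0,t]$, which means that the ray from $o$ to $\xi_t$ contains
$\gamma\bigl([0,t]\bigr)$. Therefore $\xi_t\to\gamma(+\infty)$, and
$\gamma(+\infty)\in A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Closing}]
Conditions (1) and (2) are equivalent by Theorem~\ref{thm:RankOne}(1).
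Theorems \ref{thm:Duality} and~\ref{thm:RankOne}(2) show that (2) implies (3), and they
also give the final assertion.

A rank one axis in a proper $\CAT(0)$ space is contracting (\cite{BF09}), and
contracting geodesics are Morse (\cite{ChS15}). Since $G$ is quasi-isometric to $X$,
(3) implies (4). Finally, a bi-infinite Morse quasigeodesic in the proper space $X$ is
at finite Hausdorff distance from a Morse geodesic line. Such a line bounds no flat
halfplane, so (4) implies (2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Invariant}]
Since $X$ contains a line, the Tits diameter is at least $\pi$. If it is larger, then
it is infinite by Theorems \ref{thm:Closing} and~\ref{thm:RankOne}(3). Which case
occurs is decided by condition~(4), which is invariant under quasi-isometry.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Link}]
The universal cover of $K$ is $\CAT(0)$, and it is geodesically complete because there
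are no free faces (\cite[II.5.10]{BH99}). Two directions at distance greater than $\pi$
in a vertex link extend to a geodesic line. A flat halfplane along this line would give
a path of length $\pi$ between the two directions, so the line has rank one. By
Theorem~\ref{thm:Closing}, the group $\pi_1K$ contains a rank one element. A group acting
properly on a proper $\CAT(0)$ space with a rank one element is virtually cyclic or
acylindrically hyperbolic, and in the latter case it contains a nonabelian free group
(\cite{Sis18,Osi16}). Since $\pi_1K$ is infinite and torsion-free, in the former case it
is infinite cyclic.
\end{proof}

\end{document}
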